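# Bulk universality for multi-matrix models at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove fixed-energy bulk universality for multi-matrix models without assuming weak coupling, convexity, invariance or integrability. The result holds for the matrices themselves, and for any self-adjoint polynomial $p$ in them at every bulk energy $E$ where $p-E$ is irreducible. The limits at distinct energies are independent. Special cases are the two-matrix model with arbitrary confining polynomial potentials and the singular values of products of coupled random matrices.

## 1. Introduction

Zhang [Z] related the product of two coupled Gaussian matrices to multiple orthogonal polynomials of mixed type, as a step towards local universality. This is one instance of a general problem: do interacting random matrices have the local statistics of the GOE or GUE? To my knowledge, the best previous results are the following.

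* **Integrable couplings.** Silva and Zhang [SZ] proved universality for the model of [Z], in which the coupling matrix has a single singular value. The Hermitian two-matrix model has been solved when one potential is even and the other is an even quartic [DK, Mo, DKM].
* **Weak coupling.** Figalli and Guionnet [FG] proved bulk and edge universality for small perturbations of independent convex one-matrix models, and for polynomials close to $x_1$ in independent GOE or GUE matrices.
* **Independent matrices.** Erdős, Krüger and Nemish [EKN] proved a conditional local law for polynomials in independent Wigner matrices. Guionnet, Huang and Wang [GHW] recently proved bulk universality for all noncomposite polynomials in such matrices, outside a finite set of energies. They ask for a finer description of this set, and predict superpositions of independent processes for composite polynomials.

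We remove the restrictions on the coupling.

### Setting

Let $(\beta,\mathbb F)$ be $(1,\mathbb R)$ or $(2,\mathbb C)$, and let $\mathcal H_N$ be the space of self-adjoint $N\times N$ matrices over $\mathbb F$. On $\mathcal H_N^k$ we use the Euclidean norm $|X|^2=\sum_j\operatorname{Tr}X_j^2$ and the norm $\|X\|=\max_j\|X_j\|_{\rm op}$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-D})$ for every $D$, uniformly in the parameters under discussion.

**Definition 1.** A sequence of random tuples $X\in\mathcal H_N^k$ is a *smooth ensemble* if $X$ has density proportional to $\exp(-\frac{\beta N}{2}U)$, where $U=U_N$ is $C^2$ and bounded below, and there are constants $K,K'$ such that

* (S1) $\|X\|\le K$ w.o.p.;
* (S2) $-K'\le\nabla^2U\le K'$ on $\{\|X\|\le K+1\}$.

Centred Gaussian tuples with covariance between $c/N$ and $C/N$ are smooth. So are confining multi-matrix models, at any coupling strength:

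**Proposition 2.** Let $U=\sum_j a_j\operatorname{Tr}X_j^{d_j}+\operatorname{Re}\operatorname{Tr}W$, with $a_j>0$ and $d_j\ge2$ even. Here $W$ is a fixed polynomial over $\mathbb F$ in the $X_j$ and in deterministic matrices over $\mathbb F$ of bounded norm. Give $X_j$ weight $1/d_j$ and the deterministic matrices weight $0$. If every monomial of $W$ has weight less than $1$, the ensemble is smooth.

Fix a smooth ensemble and a nonconstant polynomial $p=p^*\in\mathbb F\langle x_1,\dots,x_k\rangle$. Call $E\in\mathbb R$ **regular** if $p-E$ is not a product of two nonconstant elements of $\mathbb C\langle x\rangle$. For $p=x_1$, every energy is regular. By Volčič's free Bertini theorem [V, Theorem A], all but finitely many energies are regular unless $p$ is *composite*, that is, $p=F(q)$ with $F$ univariate of degree at least $2$. In the composite case none is regular.

For a self-adjoint matrix $M$ of size at most $N$, put $h_M(z)=\frac1N\operatorname{Im}\operatorname{Tr}(M-z)^{-1}$. Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $p(X)$, and write $h=h_{p(X)}$. In this generality the global density need not converge, so we use the empirical densities
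$$\rho_N(E,\eta)=\pi^{-1}h(E+i\eta),\qquad \rho_N(E)=\rho_N(E,N^{-1/2}).$$

### Results

**Theorem A (local law).** Let $J$ be a compact interval of regular energies and let $0<\varepsilon\le1/25$. There is $C$ such that w.o.p., for all $E,E'\in J$ and $\eta,\eta'\ge N^{-1+\varepsilon}$,
$$\rho_N(E,\eta)\le C,\qquad |\rho_N(E,\eta)-\rho_N(E',\eta')|\le C(|E-E'|+\eta+\eta')^{\varepsilon/12}.$$

For $\phi\in C_c^\infty(\mathbb R^m)$ let
$$S_N(\phi,E)=\sum_{i_1,\dots,i_m\text{ distinct}}\phi\big(N\rho_N(E)(\lambda_{i_1}-E),\dots,N\rho_N(E)(\lambda_{i_m}-E)\big).$$
Let $S_\beta(\phi)$ be the integral of $\phi$ against the $m$-point correlation function of $\mathrm{Sine}_\beta$, the GOE or GUE bulk process of intensity one.

**Theorem B (universality).** Let $E_1,\dots,E_l$ be distinct regular energies, $\phi_a\in C_c^\infty(\mathbb R^{m_a})$, and $\chi\in C_c((0,\infty)^l)$. Then
$$\mathbb E\Big[\chi\big(\rho_N(E_1),\dots,\rho_N(E_l)\big)\Big(\prod_aS_N(\phi_a,E_a)-\prod_aS_\beta(\phi_a)\Big)\Big]\longrightarrow0 .$$

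The cutoff $\chi$ only expresses that the energies lie in the bulk.

**Corollary C.**

1. Suppose the empirical spectral measure of $p(X)$ converges in probability to a deterministic $\mu$. Then $\mu$ has a locally Hölder density $\rho$ on the set of regular energies. At distinct regular energies with $\rho(E_a)>0$, the processes $\sum_i\delta_{N\rho(E_a)(\lambda_i-E_a)}$ converge jointly in law to independent $\mathrm{Sine}_\beta$ processes.
2. In the same situation, let $F$ be a real polynomial. Suppose the real roots $E_a$ of $F-E$ are simple and regular, with $\rho(E_a)>0$. Then the eigenvalues of $N(F(p(X))-E)$ converge to a superposition of independent sine processes of intensities $\rho(E_a)/|F'(E_a)|$.
3. Consider the two-matrix model $U=\operatorname{Tr}(V_1(X_1)+V_2(X_2)-\gamma X_1X_2)$, with $\gamma\ne0$ and $V_1,V_2$ arbitrary real polynomials of even degree at least $4$ with positive leading coefficients. The limiting density of $X_1$ is Hölder continuous on $\mathbb R$, and the local limit is $\mathrm{Sine}_\beta$ at every point where this density is positive.
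4. Let $\beta=2$ and $Z_j=X_{2j-1}+iX_{2j}$. Theorems A and B hold for the squared singular values of $Z_1\cdots Z_m$ at all energies $E\neq0$, for every smooth ensemble.

Part 4 includes the square case of the model in [Z] with an arbitrary coupling matrix of norm uniformly below the threshold for integrability. Parts 1 and 2 address the two questions of [GHW] for smooth ensembles. Our results do not contain theirs, since we require a density. We do not treat spectral edges.

### Method

Hamiltonian dynamics shows that $X$ has a Gaussian component of variance $t$, up to an error $t^{3/2}$ in operator norm (§2). Irreducibility lets us choose a part of this noise that acts on the spectrum of $p(X)$ near $E$ as an additive GOE or GUE matrix (§§3, 5). Applying this at all scales gives Theorem A. Applying it with $t$ slightly larger than $1/N$ reduces Theorem B to the theorem of Landon, Sosoe and Yau [LSY] on deformed Gaussian matrices.

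The flow is that of hybrid Monte Carlo [DKPR]. The free Bertini theorem was first applied to universality in [GHW]. The algebra in §3 is an elementary version of ideas from Cohn's theory of torsion modules [C] and from stability of quiver representations.

**Conventions.** For matrices, $O(\cdot)$ refers to the operator norm. A *standard Gaussian* in $\mathcal H_n$ or $\mathcal H_N^k$ has density proportional to $e^{-\beta N|G|^2/4}$, with $N$ in the exponent even when $n<N$. A net argument on the unit sphere gives:

(G) A centred Gaussian element of $\mathcal H_n^k$, $n\le N$, with covariance at most $C/N$ has norm $O(\sqrt{n/N}+N^{-1/4})$ w.o.p.

## 2. Smooth ensembles

**Proof of Proposition 2.** By Hölder's inequality for Schatten norms, $U$ is bounded below and $X$ has all moments. The quantity $\nabla^2U[Y,Y]$ is a finite sum of terms $\operatorname{Re}\operatorname{Tr}(aY_ibY_j)$ with monomials $a,b$. This gives (S2) for any $K$.

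For (S1), put
$$\xi_j=\nabla_jU,\qquad S=\tfrac12\sum_j(X_j\xi_j+\xi_jX_j),\qquad \Lambda=1+\sum_j\|X_j\|^{d_j}.$$
Then $S=\sum_j a_jd_jX_j^{d_j}+O(\Lambda^\theta)$ with $\theta<1$, so $\Lambda\le C(1+\|S\|)$.

For a unit vector $v$, consider the vector field $Y_j=\frac12(vv^*X_j+X_jvv^*)$. Its divergence is a constant in $[0,kN]$. Moreover $\partial_YU=v^*Sv=:s$ and $|\partial_Ys|\le C\Lambda$. Integration by parts gives
$$\tfrac{\beta N}2\,\mathbb Es^{2N}=(\operatorname{div}Y)\,\mathbb Es^{2N-1}+(2N-1)\,\mathbb E[s^{2N-2}\partial_Ys].$$
Hence $\|s\|_{L^{2N}}^2\le C\|s\|_{L^{2N}}+C\|\Lambda\|_{L^{2N}}$. A $\frac14$-net of the sphere with at most $9^{2N}$ points gives $\|\Lambda\|_{L^{2N}}\le C(1+\sup_v\|s\|_{L^{2N}})$. Therefore $\|\Lambda\|_{L^{2N}}\le C$, and Markov's inequality gives (S1). ∎

Let $f$ be the density of a smooth ensemble. By (S2), if $\|X\|\le K$ and $|a|\le1$, then
$$f(X+a)\ge f(X)\exp\big(-\tfrac{\beta N}2(\langle\nabla U(X),a\rangle+K')\big).\tag{1}$$

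**Lemma 3.** For each $\tau\in[N^{-1},1]$ there is a coupling of $X$ with a random tuple $A$ and a standard Gaussian tuple $P$ independent of $A$, such that w.o.p.
$$X=A+\tau P+O(\tau^3).$$

*Proof.* Let $X_0$ be a copy of $X$ and $P_0$ an independent standard Gaussian tuple. Solve $\dot X_s=P_s$, $\dot P_s=-\nabla U(X_s)$. The energy $U+\frac12|P|^2$ is conserved, so the flow is global. By Liouville's theorem it preserves the law of $(X_0,P_0)$. Taylor's formula gives
$$X_\tau=\Big(X_0-\frac{\tau^2}2\nabla U(X_0)\Big)+\tau P_0-\int_0^\tau\frac{(\tau-s)^2}2\,\nabla^2U(X_s)P_s\,ds .$$
Take $X=X_\tau$ and $P=P_0$, and let $A$ be the first bracket. It remains to bound the integral.

Call $s$ good if $\|X_s\|\le K$ and $\|\nabla^2U(X_s)P_s\|\le C$. By stationarity, (S1), (S2) and (G), each fixed $s$ is good w.o.p. By Fubini's theorem and Markov's inequality, w.o.p. the bad times in $[0,1]$ have measure at most $N^{-5}$.

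Integrating (1) gives $\mathbb P(\|X\|\le K,\ \langle\nabla U,a\rangle\le-K'-2)\le e^{-N}$. Apply this to the vectors of an orthonormal basis and their negatives. Thus w.o.p. $|\nabla U(X_0)|+|P_0|\le CN$ and $\|X_0\|\le K$.

As long as $s\le1$ and the trajectory has stayed in $\{\|X\|\le K+1\}$, we have $|\ddot P_s|\le K'|P_s|$, and so $|P_s|\le CN$. Leaving this ball would therefore require bad times of measure at least $1/(CN)$, so it does not happen. The integral is thus $O(\tau^3+N^{-4})$. ∎

Call a tuple *$(m_0,\epsilon)$-expanding* if
$$\max_j\|(1-P_L)X_jP_V\|\ge\epsilon$$
for all subspaces $V\subset L\subset\mathbb F^N$ with $\dim V\le m_0$ and $\dim L<k\dim V$. Here $P_V,P_L$ are the orthogonal projections.

**Lemma 4.** For every $m_0$ there is $\epsilon>0$ such that $X$ is $(m_0,\epsilon)$-expanding w.o.p.

*Proof.* Let $\mathcal E$ be a real subspace of $\mathcal H_N^k$, and let $B=\{\|X\|\le K,\ |P_{\mathcal E}X|\le\epsilon\}$. For $|a|\le1$, (1) gives $\mathbb P(B+a)+\mathbb P(B-a)\ge e^{-CN}\mathbb P(B)$. Sum this over a maximal $3\epsilon$-separated subset of the unit ball of $\mathcal E$. The sets $B+a$ are disjoint, as are the sets $B-a$. Hence
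$$\mathbb P(B)\le2e^{CN}(3\epsilon)^{\dim\mathcal E}.\tag{2}$$

Fix $m=\dim V$ and $m'=\dim L<km$. The pairs $V\subset L$, encoded by $N\times m'$ isometries, have an $\epsilon$-net of size $(C/\epsilon)^{\beta Nm'}$. If expansion fails, then for some pair in the net all the blocks $(1-P_L)X_jP_V$ have Hilbert–Schmidt norm at most $C\epsilon$. These blocks are the coordinates of a subspace $\mathcal E$ of dimension $\beta km(N-m')$. By (2), the probability of failure together with $\|X\|\le K$ is at most
$$C^N\epsilon^{\beta km(N-m')-\beta Nm'}\le C^N\epsilon^{N/2}$$
for large $N$. Choose $\epsilon$ small. ∎

## 3. Consequences of irreducibility

Define linear maps $D_j$ on polynomials by $f=f(0)+\sum_jx_jD_jf$. Let $\mathcal F$ be the span of all $D_{j_1}\cdots D_{j_m}p$ with $m\ge1$, and let $f_1,\dots,f_r$ be a basis of it. The space $\mathcal F$ contains $1$, and its elements have degree less than $\deg p$.

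For a subspace $V$ of a left $\mathbb F\langle x\rangle$-module, write $V^+=V+\sum_jx_jV$. Then $\mathcal F^+=\mathbb F\oplus\bigoplus_jx_j\mathcal F$ contains $p$. Therefore
$$\mathcal T_E=\mathcal F^+/\mathbb F(p-E)$$
has dimension $kr$. We write $[\,\cdot\,]_E$ for images in $\mathcal T_E$.

**Lemma 5.** Let $E,E'$ be regular.

(a) If $0\ne W\subsetneq\mathcal F$, then $\dim[W^+]_E>k\dim W$.

(b) Suppose the linear bijections $T:\mathcal F\to\mathcal F$ and $T^+:\mathcal T_E\to\mathcal T_{E'}$ satisfy $T^+[f]_E=[Tf]_{E'}$ and $T^+[x_jf]_E=[x_jTf]_{E'}$ for all $f\in\mathcal F$ and all $j$. Then $E=E'$ and $T$ is a scalar.

*Proof.* By complexification we may assume $\mathbb F=\mathbb C$.

(a) Let $g\in W$ be nonzero of minimal degree. The space $\bigoplus_jx_jW$ has dimension $k\dim W$, and its nonzero elements have degree greater than $\deg g$. So if $\dim[W^+]_E\le k\dim W$, then
$$W^+=\mathbb Cg\oplus\bigoplus_jx_jW\qquad\text{and}\qquad p-E\in W^+ .$$
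Every nonzero $f\in W^+$ is then $cg+\sum_j x_jw_j$ with $w_j\in W$ and $\deg w_j<\deg f$. By induction on the degree, $W^+\subset\mathbb C\langle x\rangle g$. Thus $g$ is a right factor of $p-E$ of smaller degree, so it is constant. It follows that $D_jW^+\subset W$ for all $j$. Since $p-E\in W^+$, we get $\mathcal F\subset W$, a contradiction.

(b) For $Y\in M_n(\mathbb C)^k$ and a linear map $\varphi:\mathcal F^+\to\mathbb C^n$, let $\Delta_Y\varphi\in\operatorname{Hom}(\mathcal F,\mathbb C^n)^k$ have components $f\mapsto\varphi(x_jf)-Y_j\varphi(f)$. If $\Delta_Y\varphi=0$, induction on the degree gives $\varphi(f)=f(Y)\varphi(1)$.

So $\varphi\mapsto(\varphi(1),\Delta_Y\varphi)$ is bijective for every $Y$, and its determinant, a polynomial without zeros, is constant. Consequently the determinant of $\varphi\mapsto(\varphi(p-E),\Delta_Y\varphi)$ is a nonzero constant times $\det(p(Y)-E)$. By block triangularity, the same is true of the determinant of $\Delta_Y$ restricted to $\operatorname{Hom}(\mathcal T_E,\mathbb C^n)$.

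The maps $T,T^+$ identify the restrictions for $E$ and $E'$. Hence $\det(p(Y)-E)=c_n\det(p(Y)-E')$ for all $Y$. For large $n$, the top-degree part of $p$ is invertible at some $Y$ [V, Lemma 2.4]. Scaling this $Y$ to infinity gives $c_n=1$. Setting $Y=0$ gives $(p(0)-E)^n=(p(0)-E')^n$ for all large $n$, so $E=E'$.

Now let $\lambda$ be an eigenvalue of $T$, and let $W_0$ and $W_1$ be the kernel and image of $T-\lambda$. Then $[W_0^+]_E$ and $[W_1^+]_E$ lie in the kernel and image of $T^+-\lambda$. Their dimensions therefore sum to at most $kr=k(\dim W_0+\dim W_1)$. By (a), $W_1=0$. ∎

**Lemma 6.** Let $\mathcal M$ be a left $\mathbb F\langle x\rangle$-module in which $\dim V^+\ge k\dim V$ whenever $\dim V\le mr$. Let $u_1,\dots,u_m\in\mathcal M$ be linearly independent, with $pu_i=e_iu_i$ for regular energies $e_i$. Then the map
$$\Psi:\mathcal F^m\to\mathcal M,\qquad (g_i)\mapsto\sum_ig_iu_i,$$
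is injective.

*Proof.* We use induction on $m$. Suppose $\mathcal K=\ker\Psi\ne0$, and let $V$ be the image of $\Psi$. The same formula defines a surjection $\bigoplus_i\mathcal T_{e_i}\to V^+$. Its kernel contains the image $\mathcal K'$ of $\mathcal K^+$ in $\bigoplus_i\mathcal T_{e_i}$. Thus
$$\dim\mathcal K'\le kmr-\dim V^+\le k(mr-\dim V)=k\dim\mathcal K .$$

Each coordinate projection $\pi_i$ is injective on $\mathcal K$. This is trivial for $m=1$, and otherwise follows from the induction hypothesis. Since $[(\pi_i\mathcal K)^+]_{e_i}=\pi_i\mathcal K'$, Lemma 5(a) forces $\pi_i\mathcal K=\mathcal F$. Counting dimensions, $\pi_i:\mathcal K'\to\mathcal T_{e_i}$ is bijective too.

By Lemma 5(b), each $\pi_i\pi_1^{-1}$ is a scalar $c_i$. So $(1,c_2,\dots,c_m)\in\mathcal K$, contradicting linear independence. ∎

Fix a compact set $\mathcal J$ of $l$-tuples $(E_1,\dots,E_l)$ of distinct regular energies. For $A\in\mathcal H_N^k$ write $Q_b=p(A)-E_b$.

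**Proposition 7.** There is $c\in(0,1)$ such that w.o.p. every $A$ with $\|A-X\|\le c$ satisfies
$$\Big\|\sum_{b,s}f_s(A)u_{bs}\Big\|^2+\sum_{b,s}\|Q_bu_{bs}\|^2\ge c\sum_{b,s}\|u_{bs}\|^2\tag{3}$$
for all tuples in $\mathcal J$ and all $u_{bs}\in\mathbb F^N$.

*Proof.* Take $m_0=lr^2$ and $\epsilon$ from Lemma 4. By perturbation, it suffices to prove (3), with a uniform constant, for all $(m_0,\epsilon)$-expanding tuples of norm at most $K$ and of any size.

Suppose no constant works. Take a sequence of tuples, energies and vectors with $\sum\|u_{bs}\|^2=1$ for which the left side of (3) tends to $0$. The Hilbert space ultraproduct $\mathcal M$ is an $\mathbb F\langle x\rangle$-module. It contains vectors $u_{bs}$, not all zero, such that
$$pu_{bs}=E_bu_{bs},\qquad\sum_{b,s}f_su_{bs}=0,$$
for some $(E_b)\in\mathcal J$.

If a subspace $V\subset\mathcal M$ had $\dim V\le m_0$ and $\dim V^+<k\dim V$, we could lift an orthonormal basis of $V^+$ extending one of $V$ to orthonormal families along the sequence. This would contradict expansion. So Lemma 6 applies to $\mathcal M$.

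For each $b$ choose a basis of the span of $u_{b1},\dots,u_{br}$. The union of these bases is linearly independent, because the $E_b$ are distinct. Expand the $u_{bs}$ in it. Lemma 6 and the independence of the $f_s$ show that all the coefficients vanish, a contradiction. ∎

**Lemma 8.** Suppose $\|A\|\le K+1$ and (3) holds. There are linear maps $\mathcal R_a:\mathcal H_N\to\mathcal H_N^k$, bounded by a constant in both norms, such that for all $a,b$ and $B\in\mathcal H_N$ the derivative of $p$ satisfies
$$Dp(A)[\mathcal R_aB]=\delta_{ab}B+LQ_b+Q_bL^*,\qquad L=L_{ab}(B)=O(\|B\|).\tag{4}$$

*Proof.* Choose a variable $x_j$ occurring in $p$. Differentiating in $x_j$ in the direction $B$ gives a sum of terms $uBv$. The corresponding tensor $\sum u\otimes v$ is nonzero and lies in $\mathbb F\langle x\rangle\otimes\mathcal F$. Since $p=p^*$, it is fixed by $u\otimes v\mapsto v^*\otimes u^*$. So it equals $\sum c_{ss'}f_s^*\otimes f_{s'}$ for a nonzero self-adjoint matrix $(c_{ss'})$. Choose $\alpha\in\mathbb F^r$ with $\sum c_{ss'}\bar\alpha_s\alpha_{s'}=\sigma\in\{\pm1\}$.

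The operator $(u_{bs})\mapsto\big(\sum f_s(A)u_{bs},(Q_bu_{bs})\big)$ has a bounded left inverse by (3). Compose this left inverse with $(u_{bs})\mapsto\sum_s\alpha_su_{as}$. We obtain bounded matrices $g_a,\ell_{abs}$ with
$$g_af_s(A)=\delta_{ab}\alpha_s-\ell_{abs}Q_b .$$
Let $\mathcal R_aB$ have $j$-th entry $\sigma g_a^*Bg_a$ and all other entries zero. Then
$$Dp(A)[\mathcal R_aB]=\sigma\sum_{s,s'} c_{ss'}(\delta_{ab}\alpha_s-\ell_{abs}Q_b)^*\,B\,(\delta_{ab}\alpha_{s'}-\ell_{abs'}Q_b).$$
Expanding gives (4). ∎

## 4. Deformed Gaussian matrices

Let $n\le N$ and $0<t\le1$. Let $D\in\mathcal H_n$ be deterministic with $\|D\|\le1$, and put $\hat H=D+\sqrt t\,G$ with $G$ standard Gaussian. Define
$$m_0(\omega)=\tfrac1N\operatorname{Tr}(D-\omega)^{-1},\qquad I_j(\omega)=\tfrac1N\operatorname{Tr}|D-\omega|^{-2j}.$$
Let $m_t(z)\in\mathbb C_+$ solve $m_t=m_0(z+tm_t)$, and put $h_t=\operatorname{Im}m_t$. (If $n=0$, all these functions vanish.)

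By [Bi], the map $z\mapsto\omega=z+tm_t(z)$ is a bijection from $\mathbb C_+$ onto $\{\omega\in\mathbb C_+:tI_1(\omega)<1\}$, with inverse $\omega\mapsto\omega-tm_0(\omega)$. Writing $z=x+iy$ and $\omega=u+iv$, we have
$$h_t(z)=h_0(\omega)=vI_1(\omega),\qquad y=v(1-tI_1(\omega)),\qquad|\omega-z|=t|m_t(z)|\le\sqrt t.\tag{5}$$
The last bound follows from Cauchy–Schwarz.

**Lemma 9.** Put $\theta=(1+t/y)/(Ny)$ and fix $\delta\in(0,\frac12)$. Uniformly in $n,D,t$, w.o.p.
$$|h_{\hat H}(z)-h_t(z)|\le N^{-\delta}(1+h_t(z))\qquad\text{for all }z\text{ with }\theta\le N^{-2\delta}.$$

*Proof.* We follow the standard method of [HT]. Let $\mathcal G=(\hat H-z)^{-1}$, $m=\frac1N\operatorname{Tr}\mathcal G$, $\tilde m=\mathbb Em$ and $R=(D-z-t\tilde m)^{-1}$. Note that $\|R\|\le1/(t\operatorname{Im}\tilde m)$. Gaussian integration by parts gives $\tilde m=m_0(z+t\tilde m)+e$, where
$$e=t\,\mathbb E\big[(m-\tilde m)\tfrac1N\operatorname{Tr}R\mathcal G\big]+\tfrac{(2-\beta)t}{N^2}\,\mathbb E\operatorname{Tr}R\mathcal G^2 .$$
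The Poincaré inequality and the identity $\operatorname{Tr}|\mathcal G|^2=N\operatorname{Im}m/y$ give, for deterministic $B$,
$$\operatorname{Var}\big(\tfrac1N\operatorname{Tr}B\mathcal G\big)\le\frac{2t\|B\|^2\operatorname{Im}\tilde m}{N^2y^3}.$$
Therefore $|e|\le\frac{2t}{N^2y^3}+\frac1{Ny}\le\frac3{Ny}$.

The point $z'=z+te$ satisfies $|z'-z|\le3\theta y$, and $m_t(z')=\tilde m-e$ by the bijection above. Harnack's inequality gives $\mathbb Eh_{\hat H}(z)=h_t(z)+O(\theta(1+h_t(z)))$.

The same gradient bound shows that $\sqrt{h_{\hat H}(z)}$ is a $C\theta$-Lipschitz function of independent unit Gaussians. It is thus within $N^{\delta/2}\theta$ of $\sqrt{\mathbb Eh_{\hat H}(z)}$ w.o.p. This proves the claim for each $z$, with room to spare. A net of polynomial size makes it uniform, since both functions are $N^2$-Lipschitz for $y\ge1/N$ and are $O(1/N)$ for $|z|\ge N$. ∎

The next lemma is a local sharpening of Biane's derivative bound [Bi].

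**Lemma 10.** Let $y\le t$ and $M\ge1$. Suppose that $h_t(x'+iy')\le M+y'/(8t)$ whenever $|x'-x|\le2\sqrt t$ and $y'\ge y$. Then $|\nabla(h_t^3)(x+iy)|\le CM^2/t$.

*Proof.* We must bound $h_t^2|m_t'|$, and we know that $h_t(z)\le2M$. We have $m_t'=m_0'/(1-tm_0')$, with $|m_0'|\le I_1$ and $\operatorname{Re}m_0'=I_1-2v^2I_2$. Hence
$$|m_t'(z)|\le\frac{I_1}{1-tI_1+2tv^2I_2},$$
with the $I_j$ evaluated at $\omega$. If $tI_1\le\frac12$, this is at most $1/t$ and we are done.

Otherwise put $v'=8Mt\ge v$ and $\omega'=u+iv'$. By (5), the preimage $z'$ of $\omega'$ satisfies $|x'-x|\le2\sqrt t$ and $y\le y'\le v'$. So $tI_1(\omega')=th_t(z')/v'\le\frac14$, and
$$\tfrac14\le t\big(I_1(\omega)-I_1(\omega')\big)\le tv'^2I_2(\omega).$$
Since $v\ge th_t(z)$, we obtain $|m_t'|\le2v'^2/(tv^2)\le128M^2/(th_t^2)$. ∎

## 5. Reduction to deformed Gaussian matrices

Let $\mathcal N(E,s)=\#\{i:|\lambda_i-E|\le s\}$.

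**Proposition 11.** There is $t_0>0$ with the following property. Let $(E_a)\in\mathcal J$, $t\in[N^{-1},t_0]$ and $w=t^{1/5}$. Then $X$ can be coupled with matrices $\hat H_a=D_a+\sqrt t\,G_a$ of random sizes $n_a\le N$, where $\|D_a\|\le1$ and, given $(D_a)_a$, the $G_a$ are independent standard Gaussians. W.o.p., for each $a$:

(i) $\mathcal N(E_a,w/2)\le n_a\le\mathcal N(E_a,2w)$.

(ii) For some integer $o_a$, the ordered eigenvalues $\hat\lambda_i$ of $\hat H_a$ satisfy
$$|\lambda_{i+o_a}-E_a-\hat\lambda_i|\le t^{1/25}\big(t+\sqrt t\,|\hat\lambda_i|\big)$$
on a range of indices covering all eigenvalues of $p(X)-E_a$ and of $\hat H_a$ in $[-w/10,w/10]$.

*Proof.* **Splitting the noise.** Let $C_0\ge1$ be a deterministic bound for the Euclidean operator norm of $(B_a)\mapsto\sum_a\mathcal R_aB_a$ in Lemma 8. Apply Lemma 3 with $\tau=C_0\sqrt t$. W.o.p. $\|A-X\|\le C\sqrt t$. So, by Proposition 7, $A$ satisfies the hypotheses of Lemma 8 w.o.p. This event depends only on $A$. Off it, set $n_a=0$.

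Condition on $A$. Let $\Pi_a$ be the spectral projection of $Q_a$ for $[-w,w]$, and let $n_a$ be its rank. Weyl's inequality gives (i).

Let the $G_a$ be independent standard Gaussians in $\Pi_a\mathcal H_N\Pi_a\cong\mathcal H_{n_a}$. The covariance of $\sqrt t\sum_a\mathcal R_aG_a$ is at most that of $\tau P$. So we can enlarge the probability space and write
$$\tau P=Z+\sqrt t\sum_a\mathcal R_aG_a,$$
where, given $A$, the tuple $Z$ is centred Gaussian and independent of the $G_a$. By (G), w.o.p. $\|Z\|\le C\sqrt t$ and $\Gamma:=\max_a\|G_a\|\le C$.

**A congruence.** Fix $b$ and put $Q'=p(A+Z)-E_b=Q_b+O(\sqrt t)$. By Taylor expansion and (4), there is $L=O(\Gamma)$ such that
$$\begin{aligned}p(X)-E_b&=Q'+\sqrt t\,(G_b+LQ_b+Q_bL^*)+O(t\Gamma+t^{3/2})\\&=(1+\sqrt tL)(Q'+\sqrt tG_b)(1+\sqrt tL)^*+O(t\Gamma+t^{3/2}).\end{aligned}$$
By Ostrowski's theorem (a consequence of min–max), this congruence multiplies each ordered eigenvalue by a factor $1+O(\sqrt t\,\Gamma)$.

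**A Schur complement.** Write $Q'$ in blocks with respect to $\Pi_b$ and $1-\Pi_b$. Then $Q'_{12}=O(\sqrt t)$, and $Q'_{22}$ has no spectrum in $[-w/2,w/2]$. Put
$$D_b=Q'_{11}-Q'_{12}(Q'_{22})^{-1}Q'_{21},$$
and let $o_b$ be the number of negative eigenvalues of $Q'_{22}$. (If the bound on $Z$ fails, set $D_b=0$.) The matrix $D_b$ depends only on $(A,Z)$, which gives the required independence.

For $|x|\le w/4$, the Schur complement of the lower block in $Q'+\sqrt tG_b-x$ is
$$\hat H_b-x+O(|x|t/w^2).$$
The full matrix has exactly $o_b$ more negative eigenvalues than this complement. Hence, within $[-w/8,w/8]$, the eigenvalues of $Q'+\sqrt tG_b$ and $\hat H_b$ agree up to the index shift $o_b$ and a relative error $O(t/w^2)$. Combining the last two steps, on the range required in (ii),
$$|\lambda_{i+o_b}-E_b-\hat\lambda_i|\le C(t\Gamma+t^{3/2})+C(\sqrt t\,\Gamma+t^{3/5})|\hat\lambda_i|.\tag{6}$$

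**Improving the bound on $\Gamma$.** First use only $\Gamma\le C$. For $t\ge N^{-1/2}$, (6), Lemma 9 and the bound $h_t\le t^{-1/2}$ give, w.o.p.,
$$\mathcal N(E_b,t)\le CNt\,h_{\hat H_b}(it)\le CN\sqrt t .$$
The resulting bound on $\mathcal N$ concerns the law of $X$ alone. After decreasing $t_0$, we may apply it with $2w$ in place of $t$, for every $t\in[N^{-1},t_0]$. By (i), $n_b\le CN\sqrt w$. Then (G) gives $\Gamma\le Cw^{1/4}=Ct^{1/20}$, and (6) implies (ii). ∎

We record a consequence. Let $z=x+iy$ with $|x|\le10\sqrt t$ and $y\ge t^{51/50}$. The error in (ii) is then at most $Ct^{1/50}|\hat\lambda_i-z|$. The unmatched eigenvalues contribute $O(y/w^2)$ to $h(E_a+z)$ and to $h_{\hat H_a}(z)$. Let $h_t$ be associated with $D_a$. By Lemma 9, w.o.p., for all such $z$ with $\theta\le N^{-2\delta}$,
$$|h(E_a+z)-h_t(z)|\le C(t^{1/50}+N^{-\delta})\big(1+h(E_a+z)\big)+Cyt^{-2/5}.\tag{7}$$

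## 6. Proof of Theorem A

Put $\delta=\varepsilon/4\le1/100$. We use §5 with $l=1$ and $E$ in a compact neighbourhood of $J$ consisting of regular energies. Let $\eta\ge\frac12N^{-1+\varepsilon}$ be smaller than a small constant, and take $t=\eta^{1-\delta}$. Then (7) applies for all $y\ge\eta$, and $t^{1/50}+N^{-\delta}\le2\eta^\delta$. Set
$$M=\max\big(1,\ \sup\{h(E+z):|x|\le3\sqrt t,\ y\ge\eta\}\big).$$
By (7), $h_t(z)\le2M+y/(8t)$ on this region. By Lemma 10, the oscillation of $h_t^3$ on the box $\mathcal B=\{|x|\le2\eta,\ \eta\le y\le2\eta\}$ is at most $CM^2\eta/t=CM^2\eta^\delta$. Using (7) again, w.o.p.
$$\operatorname*{osc}_{E+\mathcal B}h^3\le C\eta^\delta M^3.\tag{8}$$

This statement concerns $X$ alone. By a union bound it holds simultaneously for all admissible dyadic scales $\eta_j=2^{-j}$ and all admissible $E\in\eta_j\mathbb Z$.

Let $J_j$ be the $\eta_j^{1/4}$-neighbourhood of $J$, and put
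$$M_j=\max\big(1,\ \sup\{h(x+iy):x\in J_j,\ y\ge\eta_j\}\big).$$
Fix a large constant $j_0$. For $j>j_0$ we have $3\eta_j^{(1-\delta)/2}+\eta_j\le\eta_{j-1}^{1/4}-\eta_j^{1/4}$. Also, $y\,h(x+iy)$ increases with $y$. So at scale $\eta_j$ we have $M\le2M_{j-1}$ for every $E$ within $\eta_j$ of $J_j$.

Compare each point of a box with the point above it at height $2\eta_j$. Then (8) gives
$$M_j^3\le(1+C\eta_j^\delta)M_{j-1}^3 .$$
Since $M_{j_0}\le2^{j_0}$, the $M_j$ are uniformly bounded. This is the first assertion.

Now (8) bounds the oscillation of $h^3$ on each box by $C\eta_j^\delta$. Given $E+i\eta$ and $E'+i\eta'$, move both vertically through boxes to a height of order $d=|E-E'|+\eta+\eta'$, where they share a box. Summing the oscillations shows that the two values of $h^3$ differ by at most $Cd^\delta$. Finally, $|a-b|^3\le|a^3-b^3|$ for $a,b\ge0$. ∎

## 7. Proof of Theorem B

We use the following result [LSY, Theorem 2.2, and the remark after it for $\beta=2$].

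> Fix $\sigma,C>0$. Let $V\in\mathcal H_n$ be deterministic with $\|V\|\le n^C$. Let $n^{-1+\sigma}\le g\le n^{-\sigma}$, $\ell\le n^{-\sigma}$ and $gn^\sigma\le T\le n^{-\sigma}\ell^2$. Assume that
> $$C^{-1}\le\tfrac1n\operatorname{Im}\operatorname{Tr}(V-x-iy)^{-1}\le C\qquad(|x|\le\ell,\ g\le y\le10).$$
> Let $W$ be an $n\times n$ GOE or GUE matrix with limiting spectrum $[-2,2]$. Let $\rho'$ be the density at $0$ of the free convolution of the spectral measure of $V$ with the semicircle law of variance $T$. Then the correlation functions of the eigenvalues of $n\rho'(V+\sqrt TW)$, tested against any $C_c^\infty$ function, converge to those of $\mathrm{Sine}_\beta$.

Since this holds along every admissible sequence, the convergence is uniform.

Take $t=N^{-0.97}$ in Proposition 11. Then $t^{1+1/25}=o(1/N)$, so the error in (ii) is negligible on the microscopic scale. Split $G_a=(G_a'+G_a'')/\sqrt2$ into independent standard Gaussians, and put
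$$V_a=D_a+\sqrt{t/2}\,G_a',\qquad\text{so that}\qquad\hat H_a=V_a+\sqrt{t/2}\,G_a''.$$

In Steps 1–3 we drop the index $a$ and write $\rho=\rho_N(E)$. All estimates hold w.o.p., with deterministic $o(1)$ bounds. Let
$$\mathcal D(b,y_0)=\{x+iy:\ |x|\le b\sqrt t,\ y_0<y\le b\sqrt t\}.$$

**Step 1: for every fixed $c>0$, $h_0=\pi\rho+o(1)$ on $\mathcal D(8,ct)$.** By Theorem A and (7), $\rho\le C$ and $h_t=\pi\rho+o(1)$ on $\mathcal D(10,t)$.

Fix $|u|\le9\sqrt t$, put $\omega=u+iv$, and decrease $v$ from $10\sqrt t$. Initially $y=v-th_0(\omega)>t$. As long as $y>t$, (5) places the preimage of $\omega$ in $\mathcal D(10,t)$. So $h_0(\omega)=\pi\rho+o(1)$, and $y\ge v-Ct$. By continuity, $h_0=\pi\rho+o(1)$ on $\mathcal D(9,C_1t)$ for some constant $C_1$.

For $|u|\le8\sqrt t$, the positive harmonic functions $\zeta\mapsto h_0(u+t\zeta)$ on $\mathbb C_+$ are therefore within $o(1)$ of the bounded constant $\pi\rho$ on a fixed disc. By Harnack compactness and unique continuation, the same holds on every compact subset of $\mathbb C_+$. This proves the claim.

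**Step 2: the local density of $V$.** We claim that Step 1 implies
$$h_{t/2}=\pi\rho+o(1)\quad\text{on }\mathcal D(7,0).\tag{9}$$
Let $z\in\mathcal D(7,0)$ and $\omega=u+iv=z+\frac t2m_{t/2}(z)$. If $v>ct$, then $\omega\in\mathcal D(8,ct)$, and $h_{t/2}(z)=h_0(\omega)=\pi\rho+o(1)$. If $v\le ct$, then $h_{t/2}(z)\le2c$. In this case we also have $\frac t2I_1(u+ict)\le\frac t2I_1(\omega)<1$, which gives $\pi\rho\le2c+o(1)$. Since $c$ is arbitrary, (9) follows.

For $y\ge t^{1.01}$ we have $\theta\le2N^{-0.0106}$. Lemma 9 at time $t/2$ therefore gives
$$h_V=\pi\rho+o(1)\quad\text{on }\mathcal D(7,t^{1.01}).\tag{10}$$
Let $\pi\rho'$ be the boundary value at $0$ of the function $h_{t/2}$ associated with $V$ in place of $D$. Applying the argument for (9) to (10) gives
$$\rho'=\rho+o(1).\tag{11}$$

**Step 3: regularity of $V$.** Suppose $\rho\ge c_0$, for a fixed $c_0>0$. By Theorem A,
$$\mathcal N(E,s)\le2Ns\,h(E+is)\le CNs\qquad(s\ge t).$$
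Summing this bound over dyadic shells gives $h(E+i\kappa s)\le\mathcal N(E,s)/(N\kappa s)+C\kappa$. Take $\kappa$ to be a small constant and use Theorem A again. We obtain $\mathcal N(E,s)\asymp Ns$ for $\sqrt t\le s\le2w$. In particular $n\asymp Nw$, by (i).

By (ii) and the bound $\|V-\hat H\|\le\sqrt t$, the matrix $V$ has $\asymp Ns$ eigenvalues in $[-s,s]$ for $7\sqrt t\le s\le w/20$. For larger $s$ it has at most $n\le CNs$. Together with (10), this gives
$$h_V(x+iy)\asymp1\qquad\text{for }|x|\le\sqrt t,\quad t^{1.01}\le y\le10n/N.\tag{12}$$

Now $\frac Nn\hat H=\frac NnV+\sqrt T\,W$, where $W=\sqrt{N/n}\,G''$. By (12), the quoted theorem applies to $\frac NnV$ with $\sigma=0.005$ and
$$T=\frac{tN}{2n}\asymp t^{0.8},\qquad g=\frac{t^{1.01}N}n\asymp t^{0.81},\qquad\ell=\frac{\sqrt t\,N}n\asymp t^{0.3},\qquad n\asymp N^{0.806}.$$
The free convolution density at $0$ is the number $\rho'$ of Step 2. The unfolded eigenvalues are $N\rho'\hat\lambda_i$.

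**Step 4: conclusion.** Choose $c_0$ with $\operatorname{supp}\chi\subset[3c_0,\infty)^l$. Let $\mathcal V$ be the event that, for every $a$, we have $2c_0\le\rho_a'\le C$, $\|V_a\|\le2$, $n_a\asymp Nw$ and (12), with the constants found above. This event depends only on $(V_a)_a$. By (11) and Step 3, w.o.p. the cutoff in Theorem B vanishes off $\mathcal V$ and equals $\chi(\rho_1',\dots,\rho_l')+o(1)$ on $\mathcal V$.

Let $\hat S_a$ be the sum of $\phi_a$ over tuples of distinct points $N\rho_a'\hat\lambda_i$ of $\hat H_a$. Define $\hat S_a^+$ in the same way, using a nonnegative test function equal to $1$ near $\operatorname{supp}\phi_a$. By (ii) and (11), w.o.p. on $\mathcal V$,
$$|S_N(\phi_a,E_a)-\hat S_a|\le o(1)\,\hat S_a^+,\qquad|\hat S_a|\le C\hat S_a^+ .$$

Given $(V_a)_a$, the matrices $\hat H_a$ are independent. Uniformly on $\mathcal V$, the quoted theorem shows that the conditional expectation of $\hat S_a$ tends to $S_\beta(\phi_a)$, and that the conditional expectation of $\hat S_a^+$ is bounded. The exceptional events contribute $o(1)$, because all the sums are bounded by a power of $N$. Taking expectations proves Theorem B. ∎

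## 8. Proof of Corollary C

1. Let $N\to\infty$ in Theorem A with $\eta,\eta'$ fixed. It follows that the Poisson integrals of $\mu$ converge uniformly on $J$ to a Hölder function $\rho$, and that $\rho_N(E)\to\rho(E)$ in probability. Apply Theorem B with $0\le\chi\le1$ equal to $1$ near $(\rho(E_a))_a$. Sine processes are determined by their correlation functions, so convergence in law follows.

2. This follows from part 1, since $N(F(\lambda)-E)=F'(E_a)N(\lambda-E_a)+o(1)$ when $\lambda-E_a=O(1/N)$.

3. The model is smooth by Proposition 2, and every energy is regular for $p=x_1$. The empirical spectral measure converges almost surely by [G, Theorem 1.1], which covers potentials growing at least quartically. Now apply part 1.

4. The $z_j=x_{2j-1}+ix_{2j}$ and their adjoints are free generators, and $p=z_1\cdots z_mz_m^*\cdots z_1^*$ is a word in distinct generators. Suppose $p-E=fg$ with $f,g$ nonconstant. The top-degree parts of $f$ and $g$ are then monomials, so $f$ and $g$ remain nonconstant when the variables are made to commute. This is impossible for $E\ne0$, because the commutative polynomial $y_1\cdots y_{2m}-E$ is irreducible. Hence every $E\neq0$ is regular. ∎

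## References

[Bi] P. Biane, On the free convolution with a semi-circular distribution, *Indiana Univ. Math. J.* 46 (1997).

[C] P. M. Cohn, *Free Ideal Rings and Localization in General Rings*, Cambridge University Press, 2006.

[DK] M. Duits, A. B. J. Kuijlaars, Universality in the two matrix model: a Riemann–Hilbert steepest descent analysis, arXiv:0807.4814.

[DKM] M. Duits, A. B. J. Kuijlaars, M. Y. Mo, The Hermitian two matrix model with an even quartic potential, arXiv:1010.4282.

[DKPR] S. Duane, A. D. Kennedy, B. J. Pendleton, D. Roweth, Hybrid Monte Carlo, *Phys. Lett. B* 195 (1987).

[EKN] L. Erdős, T. Krüger, Y. Nemish, Local laws for polynomials of Wigner matrices, arXiv:1804.11340.

[FG] A. Figalli, A. Guionnet, Universality in several-matrix models via approximate transport maps, *Acta Math.* 217 (2016).

[G] A. Guionnet, First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models, arXiv:math/0211131.

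[GHW] A. Guionnet, J. Huang, X. Wang, Bulk universality for polynomials of Wigner matrices, arXiv:2612.10014.

[HT] U. Haagerup, S. Thorbjørnsen, A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group, *Ann. of Math.* 162 (2005).

[LSY] B. Landon, P. Sosoe, H.-T. Yau, Fixed energy universality of Dyson Brownian motion, *Adv. Math.* 346 (2019); arXiv:1609.09011.

[Mo] M. Y. Mo, Universality in the two matrix model with a monomial quartic and a general even polynomial potential, *Comm. Math. Phys.* 291 (2009).

[SZ] G. L. F. Silva, L. Zhang, Large $n$ limit for the product of two coupled random matrices, arXiv:1908.05708.

[V] J. Volčič, Free Bertini's theorem and applications, arXiv:1908.08948.

[Z] L. Zhang, Mixed type multiple orthogonal polynomials associated with the modified Bessel functions and products of two coupled random matrices, arXiv preprint, May 2016.
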